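\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
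\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lead}{lead}

\title{Modular curves on subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the union of the function fields of the curves $X_1(N)$ over a number field $k$. If an abelian variety $A$ over $k$ has a modular factor, then $A(K)$ has infinite rank. We prove a Mordell--Lang theorem for this group and for its divisible hull: a subvariety with finite stabilizer has Zariski dense $K$-points if and only if it is a translate of a sum of modular curves. We also let $A$ vary. In any dimension, we show that only finitely many subvarieties of general type, with bounded numerical invariants, contain a dense set of modular curves. The proofs combine the integrality of $q$-expansions with Rankin's method, Faltings heights, isogeny estimates and the Andr\'e--Oort theorem.
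\end{abstract}

\section{Introduction}

The modularity theorems show that many abelian varieties receive non-constant maps from the curves $X_1(N)$. This paper determines which subvarieties of abelian varieties are swept out by such maps, when no restriction is put on the level $N$.

\subsection{Mordell--Lang over the field of modular functions}

We use the model of $X_1(N)$ over $\QQ$ whose rational functions are the modular functions for $\Gamma_1(N)$ with expansion in $\QQ((q))$, where $q=e^{2\pi i\tau}$. We fix a number field $k\subset\CC$ and put
$$K=\bigcup_{N\geq 1}k(X_1(N))\subset k((q)).$$
Let $A$ be an abelian variety over $k$. A point $P\in A(K)$ is a morphism $X_1(N)_k\to A$ for some $N$, and we write $C_P$ for its image. If $P$ is not constant, we call $C_P$ a \emph{modular curve in $A$}.

In that case the points $P(d\tau)$, $d\geq1$, are linearly independent in $A(K)$, and they all lie on $C_P$. Thus Faltings' theorem \cite{Fa2} on subgroups of finite rank does not apply to $A(K)$. Its conclusion fails as well, since every sum of modular curves has dense $K$-points. Our first result says that these sums account for the whole failure.

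\begin{thmA}
Let $X\subset A_K$ be a geometrically integral closed subvariety.
\begin{itemize}
\item[(i)] Suppose that $X$ has finite stabilizer. Then $X(K)$ is dense in $X$ if and only if
\begin{equation}\label{eq:special}
X=P+C_1+\dots+C_r
\end{equation}
with $P\in A(K)$, $r\geq 0$ and modular curves $C_1,\dots,C_r$ in $A$.
\item[(ii)] In general, each irreducible component of the closure of $X(K)$ is the preimage of a subvariety of $(A/W)_K$ of the form \eqref{eq:special}, for some abelian subvariety $W\subset A$.
\item[(iii)] Let $\Gamma\subset A(\bar K)$ be the divisible hull of $A(K)$, and let $X'\subset A_{\bar K}$ be irreducible with finite stabilizer. Then $X'\cap\Gamma$ is dense in $X'$ if and only if, for some $m\geq1$, the image of $X'$ under multiplication by $m$ has the form \eqref{eq:special} with $P\in\Gamma$.
\end{itemize}
\end{thmA}

The subvariety $X$ need not be defined over $k$. For example, a non-isotrivial curve in $A_K$ has only finitely many $K$-points. Further, a smooth subvariety of $A$ with ample cotangent bundle contains only finitely many modular curves; see Corollary \ref{cor:ample}.

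\subsubsection{Principal ideas of Theorem A}

A differential-algebraic argument bounds the geometric height of the points of $X(K)$ outside a proper closed subset. In a lattice of infinite rank this does not give finiteness. The main step is to show that a point of bounded height is a sum $a+\sum Q_i(d_i\tau)$ of boundedly many terms, with $a$ constant and the $Q_i$ taken from a finite set. For this we attach to each point a Dirichlet polynomial. The formal group of the N\'eron model bounds its denominators, and Rankin's method bounds its number of terms. Finally, when the ratios $d_i/d_j$ vary, the Andr\'e--Oort theorem lets us treat the $d_i\tau$ as independent variables.

\subsection{Varying the abelian variety}

A subvariety of an abelian variety is of general type exactly when its stabilizer is finite. We say that $X\subset A$ \emph{generates} $A$ if $X-X$ does.

\begin{thmB}
Let $B\geq 1$. Consider triples $(A,\lambda,X)$ over $k$, where $(A,\lambda)$ is a polarized abelian variety and $X\subset A$ is a geometrically integral subvariety with finite stabilizer which generates $A$. Up to $k$-isomorphisms and translations, there are only finitely many such triples for which $\dim A$, $\deg\lambda$ and $\deg_\lambda X$ are at most $B$ and the union of the modular curves contained in $X$ is dense in $X$.
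\end{thmB}

The last hypothesis holds whenever $X$ has positive dimension and is dominated over $k$ by a product of curves $X_1(N_i)$. Behind Theorem B lies a Northcott property. We denote by $\hh_\lambda(P)$ the $\lambda$-degree of $P:X_1(N)_k\to A$ divided by the degree of $j:X_1(N)\to\PP^1$.

\begin{thmC}
Let $B\geq1$. Up to $k$-isomorphisms, there are only finitely many polarized abelian varieties $(A,\lambda)$ over $k$, with $\dim A\leq B$ and $\deg\lambda\leq B$, which are generated by the curves $C_P$ with $P\in A(K)$, $P(\infty)=0$ and $\hh_\lambda(P)\leq B$.
\end{thmC}

It follows, for instance, that in each dimension only finitely many geometrically simple principally polarized abelian varieties over $k$ have a modular curve on a theta divisor; see Corollary \ref{cor:simple}.

\subsubsection{Principal ideas of Theorems B and C}

The extreme coefficients of the Dirichlet polynomial of $P$ are tangent vectors of $A$. They are short if $\hh_\lambda(P)$ is small, and a determinant formed from them is a nonzero integer. This bounds the Faltings height by an arbitrarily small multiple of the logarithm of the conductor. A known inequality in the opposite direction then bounds both quantities, which gives Theorem C. For Theorem B we write $X$ as a sum of modular curves and we bound their heights uniformly.

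\subsection{Comparison to known results}

The Mordell--Lang theorem of Faltings, Hindry and McQuillan \cite{Fa2,McQ} treats groups of finite rank. It covers $A(k(X_1(N)))$ for each single $N$, and we use it for the constant points. Buium--Poonen \cite{BP} studied the interaction between a fixed modular parametrization and a group of finite rank. We do not know of a published description of the $K$-points on subvarieties of dimension at least two.

Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite[Conjecture 1.1]{BGGP} conjectured that only finitely many curves over $\QQ$ of a given genus $g\geq2$ are dominated by some $X_1(N)$. They proved this for new parametrizations and for levels in certain restricted sets, by recovering a curve from finitely many Fourier coefficients. Theorem B solves the corresponding problem for subvarieties of abelian varieties of arbitrary dimension; their statement is the case of a curve in its Jacobian.

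For the usual parametrization of an elliptic curve over $\QQ$, the finiteness in Theorem C follows from lower bounds for the modular degree, see Watkins \cite{Wa}. These rest on the relation between modular degree and Faltings height, which Frey \cite{Fr} and von K\"anel \cite{vK} used to bound heights. We also use von K\"anel's argument for bounding the height of an isogeny factor.

Our results are not effective. They concern the tower $X_1(N)$ over a fixed number field, and the method does not cover compact Shimura curves since it needs a cusp.

\subsection{Plan of the paper}

Section \ref{sec:dirichlet} attaches Dirichlet polynomials to points, and Section \ref{sec:bounded} describes the points of bounded height. Section \ref{sec:geometry} contains two geometric results. We prove Theorem A in Section \ref{sec:ml} and Theorem C in Section \ref{sec:northcott}. Theorem B and some applications follow in Section \ref{sec:uniform}.

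\subsection{Conventions and notations}

Topological terms refer to the Zariski topology. We write $K_\QQ$ and $F$ for the fields defined like $K$, with $k$ replaced by $\QQ$ and $\CC$ respectively. We put $\mu_N=\deg(j:X_1(N)\to\PP^1)$. The height $\hh=\hh_\lambda$ is defined on $F$-points of complex abelian varieties in the same way as above. It is a quadratic form, invariant under translation by constants.

We write $(V_dP)(\tau)=P(d\tau)$ and
$$\Lambda(A)=\{P\in A(K):P(\infty)=0\}=\varinjlim_N\Hom(J_1(N)_k,A).$$
This group is torsion free, and $A(K)=A(k)\oplus\Lambda(A)$. If $A'=\Res_{k/\QQ}A$, with the polarization $\lambda'$ induced by $\lambda$, then
\begin{equation}\label{eq:weil}
\Lambda(A)=\Lambda(A'),\qquad \hh_{\lambda'}=[k:\QQ]\,\hh_\lambda,
\end{equation}
compatibly with the $V_d$. Here $\Lambda(A')$ is formed with $K_\QQ$.

For an irreducible subvariety $X$ of an abelian variety over an algebraically closed field, $\Sp(X)$ is the union of the translates of nonzero abelian subvarieties contained in $X$. If $X$ has finite stabilizer, then $\Sp(X)$ is a proper closed subset by the theorem of Ueno and Kawamata \cite{Ka}.

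\section{Formal groups and Dirichlet polynomials}\label{sec:dirichlet}

In this section $A$ is an abelian variety over $\QQ$ of dimension $g$, and $\ft=\Lie A$. We first encode the points of $\Lambda(A)$ by Dirichlet polynomials, and then we prove integrality properties of these polynomials. The passage from formal groups to Dirichlet series goes back to Cartier and Honda \cite{Ho}.

\subsection{The polynomial of a point}

For a ring or module $R$, let $\cD(R)$ be the set of formal sums $\sum_{n\geq1}r_n[n]$ with $r_n\in R$, subject to the rule $[m][n]=[mn]$. Let $\cP(R)$ be the set of finite sums. Its elements are the polynomials in the variables $z_p=[p]$, $p$ prime. If $R$ is a domain then so is $\cD(R)$, as one sees from the terms of least index. Taking $R=\FF_p$, we obtain Gauss' lemma: the norm $|\sum r_n[n]|_p=\sup|r_n|_p$ is multiplicative on $\cD(\ZZ)\otimes\QQ$.

Let $\mathcal A$ be the N\'eron model of $A$ over $\ZZ$. We choose coordinates on its formal group $\hat{\mathcal A}$. They identify $\ft_\ZZ=\Lie\mathcal A$ with $\ZZ^g$. Put $\cG=\hat{\mathcal A}(q\ZZ[[q]])$. For $\gamma\in\cG$ we write
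$$\log\gamma=\sum b_nq^n,\qquad D(\gamma)=\sum b_n[n]\in\cD(\ft).$$
The homomorphism $D$ is injective, and it turns $q\mapsto q^d$ into multiplication by $[d]$.

\begin{lemma}\label{lem:formal}
We have $\Lambda(A)\subset\cG$. There is a $g\times g$ matrix $\cE$ over $\cD(\QQ)$, with constant term the identity, such that $D(\cG)=\cE\,\cD(\ZZ)^g$.
\end{lemma}
\begin{proof}
For $N\geq5$, the curve $X_1(N)$ has a smooth model over $\ZZ$ which classifies generalized elliptic curves with an embedding of the group scheme of $N$-th roots of unity; see \cite[\S9.3]{DI}. The Tate curve is a $\ZZ[[q]]$-point of this model. By the N\'eron property any $P\in\Lambda(A)$ extends to the model. Hence $P$ gives a point of $\mathcal A(\ZZ[[q]])$, which vanishes at $q=0$.

Let $e_i(q)\in\cG$ have $i$-th coordinate $q$ and all other coordinates zero. By successive approximation, each element of $\cG$ is a unique $q$-adically convergent sum $\sum_{n,i}r_{n,i}e_i(q^n)$ in the formal group, with $r_{n,i}\in\ZZ$. All such sums converge in $\cG$. We take the $D(e_i)$ as the columns of $\cE$.
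\end{proof}

For a newform $f=\sum a_n(f)q^n$ of weight two and level $N_f$, let $A_f$ be Shimura's quotient of $J_1(N_f)$, and let $\varphi_f\in\Lambda(A_f)$ be the natural map. We use the following facts, which are collected in \cite[\S3.1]{BGGP}. The variety $A_f$ is simple over $\QQ$, and its isogeny class determines $f$ up to Galois conjugacy. Its endomorphism algebra is the coefficient field $E_f$, of degree $\dim A_f$. The eigendifferentials of $E_f$ pull back to the conjugates of $f$. Finally, the maps $V_d\varphi_f$, with $dN_f\mid N$ and $f$ taken up to conjugacy, induce an isogeny from $J_1(N)$ to the corresponding product of the $A_f$.

We call $A$ \emph{modular} if it is isogenous to a product $\prod_{i=1}^sA_{f_i}^{r_i}$, with pairwise non-conjugate $f_i$. For any $A$, all points of $\Lambda(A)$ factor through the largest modular abelian subvariety. For the rest of this section we assume that $A$ is modular. Then
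\begin{equation}\label{eq:isotypic}
\End(A)\otimes\QQ\cong\prod_i \mathrm M_{r_i}(E_{f_i}),\qquad \ft=\bigoplus_i\ft_i,\qquad \ft_i\cong E_{f_i}^{r_i}.
\end{equation}
Let $T_n$ be the central element $(a_n(f_i))_i$. We define
$$\cL=\sum_{n\geq1}n^{-1}T_n[n],\qquad c(P)=\cL^{-1}D(P)\quad\text{for }P\in\Lambda(A).$$
Then $c(V_dP)=[d]c(P)$, and $c(\beta P)=\beta c(P)$ for $\beta\in\End(A)$.

\begin{lemma}\label{lem:poly}
The map $c$ induces an isomorphism $\Lambda(A)\otimes\QQ\cong\cP(\ft)$.
\end{lemma}
\begin{proof}
Integrating the conjugates of $f\,dq/q$ gives $\log\varphi_f=\sum n^{-1}a_n(f)v_fq^n$, where $v_f$ is a nonzero element of the $E_f$-line $\Lie A_f$. The space $\Lambda(A)\otimes\QQ$ is spanned by the points $V_d(u\circ\varphi_f)$ with $u\in\Hom(A_f,A)$. The injective map $c$ sends such a point to $[d]u(v_f)$, and the vectors $u(v_f)$ span $\ft$.
\end{proof}

\subsection{Integrality}

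In part (iii) below we use the theorem of Calegari--Dimitrov--Tang \cite{CDT}: a modular form for a subgroup of finite index in $\mathrm{SL}_2(\ZZ)$, holomorphic on the upper half plane, meromorphic at the cusps and with expansion in $\ZZ[[q]]$, is modular for a congruence subgroup.

\begin{proposition}\label{prop:integral}
Let $A$ be modular.
\begin{itemize}
\item[(i)] There is an integer $m\geq1$ with $c(\Lambda(A))\subset m^{-1}\cP(\ft_\ZZ)$.
\item[(ii)] If $P_1,\dots,P_g\in\Lambda(A)$, then $\det(c(P_1),\dots,c(P_g))\in\cP(\ZZ)$.
\item[(iii)] The group $\cG/\Lambda(A)$ is torsion free.
\end{itemize}
\end{proposition}
\begin{proof}
Put $\cM=\cE^{-1}\cL$. Lemma \ref{lem:formal} gives $\cM c(P)\in\cD(\ZZ)^g$ for all $P\in\Lambda(A)$. By Lemma \ref{lem:poly}, each basis vector of $\ft_\ZZ$ has a nonzero multiple in $c(\Lambda(A))$. Hence the entries of $\cM$ lie in $\cD(\ZZ)\otimes\QQ$. The constant term of $\det\cM$ is $1$, so $|\det\cM|_p\geq1$ for all $p$.

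Choose $m$ such that $m\cdot\mathrm{adj}(\cM)$ is integral. Then
$$m\det(\cM)\,c(P)\qquad\text{and}\qquad\det(\cM)\det(c(P_1),\dots,c(P_g))$$
have integer coefficients. Gauss' lemma gives (i) and (ii).

To prove (iii), suppose that $\gamma\in\cG$ and $n\gamma=P\in\Lambda(A)$, with $P$ of level $N$. The series $\log\gamma=n^{-1}\log P$ converges on the upper half plane. The resulting map to $A(\CC)$ is invariant under the subgroup of finite index in $\Gamma_1(N)$ on which the periods of $\log P$ are divisible by $n$, and it extends to the cusps.

The scheme $\mathcal A$ is quasi-projective \cite[\S6.4]{BLR}. We embed it in a projective space over $\ZZ$ so that the zero section is $(1:0:\dots:0)$. Each affine coordinate $x$ of $\gamma$ then lies in $\ZZ[[q]]$. It is algebraic over $\QQ(j)$, because $n\gamma\in A(K_\QQ)$. Choose a nonzero $b\in\ZZ[j]$ such that $bx$ is integral over $\QQ[j]$, and let $\Delta$ be the discriminant form. The form $\Delta^{\deg b}\,bx$ is holomorphic on the upper half plane and lies in $\ZZ[[q]]$. By \cite{CDT}, the function $x$ is invariant under some $\Gamma(N')$. It is also invariant under $\tau\mapsto\tau+1$, hence under $\Gamma_1(N')$. Thus $x\in K_\QQ$ and $\gamma\in\Lambda(A)$.
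\end{proof}

\section{Points of bounded height}\label{sec:bounded}

We first express $\hh(P)$ in terms of $c(P)$. We then deduce the structure of sequences of bounded height.

\subsection{Rankin's method}

Let $(A,\lambda)$ be a polarized modular abelian variety over $\QQ$, and let $\|\cdot\|$ be the norm on $\ft_\CC$ given by the Riemann form of $\lambda$. We have $\ft_\CC=\bigoplus_f\ft_f$, where $f$ runs over all conjugates of the $f_i$ and $T_n$ acts on $\ft_f$ by $a_n(f)$. The Rosati involution is the adjoint for the Riemann form, and it preserves the centre of $\End(A)\otimes\QQ$. Thus the $T_n$ are normal operators, and the decomposition is orthogonal.

For $c\in\cP(\ft_\CC)$ we write $\cL c=\sum b_n[n]$, and we define
$$H(c)=\lim_{s\to0^+}s\sum_n\|b_n\|^2n^{-s},\qquad \nu_f=\lim_{s\to0^+}s\sum_n|a_n(f)|^2n^{-2-s},\qquad \nu=\min_f\nu_f.$$
Rankin's formula says that for a cusp form $G=\sum a_nq^n$ of weight two on $\Gamma_1(N)$, the series $\sum|a_n|^2n^{-2-s}$ has residue $48\pi\mu_N^{-1}\int_{X_1(N)}|G|^2dx\,dy$ at $s=0$. So the limits exist and $\nu>0$. If $c=c(P)$, then the $\lambda$-degree of $P$ is $4\pi^2\int\|\sum nb_nq^n\|^2dx\,dy$. Therefore
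\begin{equation}\label{eq:rankin}
\hh_\lambda(P)=\frac{\pi}{12}H(c(P)).
\end{equation}

For a prime $p$ we can write $c=\sum_lz_p^lc_l$ with $c_l$ free of $z_p$. We call the nonzero $c_l$ the \emph{slices} of $c$ at $p$. Put
$$\theta_p=\Bigl(\frac{1-p^{-1/2}}{1+p^{-1/2}}\Bigr)^4,\qquad \theta=\prod_p\min(1,2\theta_p).$$
Since $\theta_p\to1$, the number $\theta$ is a positive absolute constant.

\begin{lemma}\label{lem:slice}
We have $H([d]c)=H(c)$, and $H(w)\geq\nu\|w\|^2$ for $w\in\ft_\CC$. The slices $c_l$ of $c$ at $p$ satisfy $H(c)\geq\theta_p\sum_lH(c_l)$.
\end{lemma}
\begin{proof}
Let $S$ be a finite set of primes containing those which occur in $c$, and let $c_f$ be the component of $c$ in $\cP(\ft_f)$. The series $\sum n^{-1}a_n(f)[n]$ is the product of its Euler factors
$$L_{f,p}(z_p)=(1-\alpha z_p)^{-1}(1-\alpha'z_p)^{-1},\qquad |\alpha|,|\alpha'|\leq p^{-1/2}.$$
Write each index $n$ as a product of primes in $S$ times an integer prime to $S$. Then the series defining $H(c_f)$ and $\nu_f$ both factor, and their parts prime to $S$ agree. Their $S$-parts converge at $s=0$. Parseval's formula on the torus $|z_p|=1$, $p\in S$, with its probability measure gives
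$$H(c)=\sum_f\nu_f\int\|c_f(z)\|^2\prod_{p\in S}\rho_{f,p}(z_p)\,dz,\qquad \rho_{f,p}=\frac{|L_{f,p}|^2}{\int|L_{f,p}|^2}.$$
The first two assertions follow at once. For the third, use $\rho_{f,p}\geq\theta_p$ and integrate over $z_p$.
\end{proof}

The product of all $\theta_p$ is zero, so we can not simply iterate this lemma. The way around is that nothing is lost at $p$ unless there are at least two slices.

For $\varepsilon\in\{\pm1\}^S$ we order the monomials in the $z_p$, $p\in S$, as follows. Given two monomials, take the largest $p$ at which their exponents differ. The larger exponent wins if $\varepsilon_p=1$, and the smaller one wins if $\varepsilon_p=-1$. This total order is compatible with multiplication. For $c\neq0$, let $\lead_\varepsilon(c)$ be the coefficient of the largest monomial occurring in $c$.

\begin{lemma}\label{lem:lead}
If $c\neq0$ involves only primes in $S$, then
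$$H(c)\geq\theta\nu\,2^{-|S|}\sum_\varepsilon\|\lead_\varepsilon(c)\|^2.$$
\end{lemma}
\begin{proof}
Let $p=\max S$, and let $c^+$ and $c^-$ be the highest and the lowest slice at $p$. If there is only one slice, then $H(c)=H(c^+)=H(c^-)$. Otherwise $H(c)\geq\theta_p(H(c^+)+H(c^-))$. In both cases
$$H(c)\geq\min(1,2\theta_p)\cdot\tfrac12\bigl(H(c^+)+H(c^-)\bigr).$$
We repeat this for the remaining primes, and finally we use $H(w)\geq\nu\|w\|^2$.
\end{proof}

\begin{lemma}\label{lem:terms}
Let $B\geq1$. For $P\in\Lambda(A)$ with $H(c(P))\leq B$, the number of terms of $c(P)$ is bounded and its coefficients lie in a finite set, independently of $P$.
\end{lemma}
\begin{proof}
Take $m$ as in Proposition \ref{prop:integral} (i), and let $|c|^2$ be the sum of the squared norms of the coefficients of $c$. It suffices to bound $|c|$ for all nonzero $c\in m^{-1}\cP(\ft_\ZZ)$ with $H(c)\leq B$.

By Lemma \ref{lem:lead} there is $\eta>0$ such that $H(c)\geq2\eta$ for all nonzero $c\in m^{-1}\cP(\ft_\ZZ)$. Choose $p_0$ such that $(\theta_p^{-1}-1)B\leq\eta$ for $p>p_0$, and put $\kappa=\frac12\nu\prod_{p\leq p_0}\theta_p$. We claim that $H(c)\leq B$ implies
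\begin{equation}\label{eq:excess}
H(c)-\eta\geq\kappa|c|^2.
\end{equation}
We use induction on the number of primes $p>p_0$ which occur in $c$. If there is none, Lemma \ref{lem:slice} gives $H(c)-\eta\geq\frac12H(c)\geq\kappa|c|^2$.

Now let $p>p_0$ occur. If $c$ has a single slice at $p$, we replace $c$ by that slice. Otherwise there are at least two slices $c_l$, and $\sum H(c_l)\leq\theta_p^{-1}H(c)\leq H(c)+\eta$. Hence
$$\sum_l\bigl(H(c_l)-\eta\bigr)\leq H(c)-\eta.$$
All terms on the left are positive, so $H(c_l)\leq B$. Summing \eqref{eq:excess} over the $c_l$ proves it for $c$.
\end{proof}

\subsection{Decomposition of bounded sequences}

A sequence of tuples $(d_{n,0},\dots,d_{n,r})$ of positive integers is \emph{separated} if, for all $i\neq i'$, the ratio $d_{n,i}/d_{n,i'}$ takes each value for only finitely many $n$. The next result, like the prime by prime induction above, is analogous to Cassels' treatment \cite{Cas} of small cyclotomic integers as sums of few roots of unity.

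\begin{proposition}\label{prop:structure}
Let $A$ be any abelian variety over $k$, and let $P_n\in\Lambda(A)$ be a sequence of bounded height. After passing to a subsequence, there are $Q_0,\dots,Q_r\in\Lambda(A)$, with $Q_i\neq0$ for $i\geq1$, and a separated sequence with $d_{n,0}=1$, such that
$$P_n=\sum_{i=0}^rV_{d_{n,i}}Q_i.$$
\end{proposition}
\begin{proof}
By \eqref{eq:weil} we may assume that $k=\QQ$, and then that $A$ is modular and nonzero.

1. By \eqref{eq:rankin} and Lemma \ref{lem:terms}, along a subsequence we have $c(P_n)=\sum_{l=0}^t[e_{n,l}]w_l$. Here $e_{n,0}=1$, the vectors $w_l$ do not depend on $n$, and $w_0$ may be zero. We can also arrange that each ratio $e_{n,l}/e_{n,l'}$ is either constant or takes each value finitely often.

Having constant ratio is an equivalence relation on the indices $l$. Let $I_0\ni0,I_1,\dots,I_r$ be its classes, and put $d_{n,i}=\gcd\{e_{n,l}:l\in I_i\}$. For $l\in I_i$ the quotient $e_{n,l}/d_{n,i}$ does not depend on $n$. So the $d_{n,i}$ form a separated sequence, and $c(P_n)=\sum_i[d_{n,i}]c_i$ with fixed $c_i\in\cP(\ft)$.

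2. By Lemma \ref{lem:poly} there is a least $m\geq1$ such that $mc_i=c(Q_i)$ with $Q_i\in\Lambda(A)$ for all $i$. Then $mP_n=\sum V_{d_{n,i}}Q_i$. Suppose that a prime $p$ divides $m$. Fix one of the $g$ coordinates, and let $u_i\in\cD(\FF_p)$ be the reduction of this coordinate of $\cE^{-1}D(Q_i)$. Then $\sum_i[d_{n,i}]u_i=0$ for all $n$.

Assume that some $u_i$ is nonzero. View the fraction field of $\cD(\FF_p)$ as a vector space over that of $\cP(\FF_p)$. There is a linear form $\ell$ on this space such that the $\ell(u_i)$ are polynomials, not all zero. We get $\sum_i[d_{n,i}]\ell(u_i)=0$. For large $n$ the summands have no monomial in common, since the sequence is separated. This is a contradiction.

Hence all $Q_i$ lie in $p\cG$, and so in $p\Lambda(A)$ by Proposition \ref{prop:integral} (iii). This contradicts the minimality of $m$. Thus $m=1$, and it remains to discard the indices $i\geq1$ with $Q_i=0$.
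\end{proof}

\section{Two geometric results}\label{sec:geometry}

In the first part of this section we bound the height of $F$-points on subvarieties, uniformly in families. In the second part we show that separated sequences are generic.

\subsection{A uniform height bound}

For a single subvariety defined over $\CC$, the next result follows from work of Yamanoi \cite{Ya}. We need families and non-constant subvarieties. The proof uses Kolchin's logarithmic derivative \cite{Ko}, in the spirit of Buium \cite{Bu}.

\begin{proposition}\label{prop:height}
Let $\mathcal A$ be a projective abelian scheme over a complex variety $S$, with a relatively ample line bundle, and let $\mathcal X\subset\mathcal A_F$ be closed. There is a number $B'$ with the following property. If $s\in S(\CC)$ and $P\in\mathcal X_s(F)$ satisfy $\hh(P)>B'$, then $P+W_F\subset\mathcal X_s$ for some nonzero abelian subvariety $W\subset\mathcal A_s$.
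\end{proposition}
\begin{proof}
After stratifying $S$, we may assume that a power of the line bundle embeds $\mathcal A$ in $\PP^m_S$, and that the relative invariant differentials have a basis $\omega_1,\dots,\omega_g$.

1. For $x\in\CC(X_1(N))$, let $\hgt(x)$ be the number of poles of $x$, counted with multiplicity, divided by $\mu_N$. This is well defined on $F$. The numbers $\hgt(x+y)$ and $\hgt(xy)$ are at most $\hgt(x)+\hgt(y)$, and $\hgt(1/x)=\hgt(x)$. For a root $x\in F$ of a monic polynomial with coefficients $a_i\in F$ we have $\hgt(x)\leq\sum\hgt(a_i)$.

Put $\partial=d/dj$. The canonical degree of $X_1(N)$ is at most $\mu_N/6$, so $dj$ has at most $3\mu_N$ zeros. Hence
\begin{equation}\label{eq:derivative}
\hgt(\partial x)\leq2\hgt(x)+3,\qquad \hgt(\omega/dj)\leq3
\end{equation}
for all $x\in F$ and all holomorphic differentials $\omega$ on $X_1(N)$.

2. Suppose that $(s_n,P_n)$ are counterexamples with $\hh(P_n)\to\infty$. Let $U$ be the ultrapower of $(F,\partial)$ for a non-principal ultrafilter. Its field of constants is the ultrapower $\Omega$ of $\CC$, which is algebraically closed. Let $U_0\subset U$ consist of the classes of sequences on which $\hgt$ is bounded. By step 1, this is a differential subfield which contains $\Omega$ and $F$ and which is algebraically closed in $U$.

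The $s_n$ define an abelian variety $A$ over $\Omega$ and a closed subset $X\subset A_{U_0}$. The $P_n$ define a point $P\in X(U)$. It is not in $A(U_0)$, because $\hh(P_n)$ is at most the sum of $\hgt$ over the affine coordinates of $P_n$. Let $Z\subset X$ be the closure of $P$ in $A_{U_0}$. The extension $U_0(P)/U_0$ is regular and non-trivial. So $Z$ is geometrically integral and of positive dimension.

3. Let $v$ be the invariant vector field on $A_U$ such that $\omega_i(v)$ is the class of the sequence $P_n^*\omega_i/dj$. By \eqref{eq:derivative} it is defined over $U_0$. Let $\partial$ act on the structure sheaf of $A_U=A\times_\Omega U$ through the second factor, and let $t_P$ be the translation by $P$. For local functions $G$, the chain rule gives
$$\partial(G(P))=((\partial+v)G)(P),\qquad \partial(t_P^*G)=t_P^*((\partial+v)G).$$
By the first identity the ideal of $Z$ is stable under $\partial+v$. By the second, the ideal of $Z_U-P$ is stable under $\partial$. For any $\Omega$-vector space $E$, a $\partial$-stable $U$-subspace of $E\otimes_\Omega U$ is spanned by its intersection with $E$. Therefore $Z_U=P+W_U$ for an integral subvariety $W\subset A$ containing $0$.

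4. Let $w\in W(\Omega)$. Then $Z-w$ is defined over $U_0$ and contains $P$, so it contains $Z$. Thus $W+w=W$. It follows that $W$ equals its own stabilizer, and so it is a nonzero abelian subvariety with $P+W_U\subset X_U$. We apply \L o\'s' theorem to a finite system of equations for $W$. For infinitely many $n$ we obtain a closed subgroup $W_n\subset\mathcal A_{s_n}$ of positive dimension with $P_n+W_n\subset\mathcal X_{s_n}$. Its identity component contradicts the choice of $P_n$.
\end{proof}

We shall apply this in two cases. In the first, $S$ is a point. In the second, $\mathcal X$ is defined over $\CC$, and it runs over finitely many families containing all complex triples $(A,\lambda,X)$ with $X$ irreducible and with $\dim A$, $\deg\lambda$ and $\deg_\lambda X$ bounded.

\subsection{Separated sequences are generic}

Let $\Phi_M$ be the modular polynomials. We use Pila's Andr\'e--Oort theorem \cite{Pi} in the following form. The points of a hypersurface in $\CC^n$ all of whose coordinates are singular moduli lie in finitely many hypersurfaces of the shape $x_a=\mathrm{const}$ or $\Phi_M(x_a,x_b)=0$ with $a\neq b$. The passage to a uniform statement is an instance of automatic uniformity, compare \cite{Sc}.

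\begin{lemma}\label{lem:generic}
Let $Y=X_1(N)_\CC$, let $\sigma:Y^{r+1}\to\PP^m$ be a morphism, let $(d_{n,i})$ be separated and let $\delta\geq1$. For all large $n$, any irreducible subvariety of $\PP^m$ of degree at most $\delta$ which contains $\sigma(d_{n,0}\tau,\dots,d_{n,r}\tau)$ for all $\tau$ contains the image of $\sigma$.
\end{lemma}
\begin{proof}
Such a subvariety is the common zero set of forms of degree $\delta$. Suppose that one of these forms does not vanish on the image of $\sigma$. It defines a divisor in a fixed linear system on $Y^{r+1}$. Its push-forward under $j$ is a divisor of fixed multidegree on $(\PP^1)^{r+1}$, which contains the curve $S_n=\{(j(d_{n,i}\tau))_i\}\subset\CC^{r+1}$. Thus there is a list of distinct monomials $M_1,\dots,M_t$, independent of $n$, which are linearly dependent on $S_n$.

It follows that the nonzero polynomial $\det(M_a(x^{(b)}))_{a,b}$ on $(\CC^{r+1})^t$ vanishes on $S_n^t$. The variety $S_n^t$ is irreducible, and the tuples of singular moduli are dense in it. So it lies in one of the finitely many hypersurfaces given by Pila's theorem. No coordinate is constant on $S_n^t$, and two coordinates from different factors are independent. Hence $\Phi_M(j(d_{n,i}\tau),j(d_{n,i'}\tau))=0$ identically, for some $i\neq i'$ and some bounded $M$. This means that $M$ is the product of the numerator and the denominator of the reduced fraction $d_{n,i}/d_{n,i'}$. That can happen for only finitely many $n$.
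\end{proof}

\section{Proof of Theorem A}\label{sec:ml}

We first prove a statement which allows a group of constants of finite rank. We then deduce the three parts of the theorem.

\begin{proposition}\label{prop:core}
Let $\Gamma_0\subset A(\bar k)$ be a subgroup of finite rank, and let $X\subset A_{\bar F}$ be irreducible with finite stabilizer. If $X\cap(\Gamma_0+\Lambda(A))$ is dense in $X$, then
$$X=a+Q_0+C_{Q_1}+\dots+C_{Q_r}$$
with $a\in\Gamma_0$, $Q_0\in\Lambda(A)$ and nonzero $Q_1,\dots,Q_r\in\Lambda(A)$.
\end{proposition}
\begin{proof}
1. The closure of any subset of $\Gamma_0+\Lambda(A)$ is defined over the countable field $\bar kK\subset F$. So there are only countably many such closures. Hence we can choose points $P_n\in X\cap(\Gamma_0+\Lambda(A))$ outside $\Sp(X)$ such that every subsequence is dense in $X$. Their heights are bounded by Proposition \ref{prop:height}. By Proposition \ref{prop:structure} we may assume that
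$$P_n=a_n+\sum_{i=0}^rV_{d_{n,i}}Q_i,\qquad a_n\in\Gamma_0,\quad d_{n,0}=1.$$
Put $Z=Q_0+C_{Q_1}+\dots+C_{Q_r}$. Then $P_n\in a_n+Z$.

2. Choose $Y=X_1(N)_\CC$ such that $X$ and all $Q_i$ are defined over $\CC(Y)$. Let $\mathcal X$ be the closure of $X$ in $A_\CC\times Y$, and consider
$$\sigma:Y^{r+1}\to A_\CC\times Y,\qquad (y_0,\dots,y_r)\mapsto\Bigl(\sum_iQ_i(y_i),\,y_0\Bigr).$$
In a fixed projective embedding, the translates $\mathcal X-a_n$ all have the same degree. The $n$-th of them contains $\sigma(d_{n,0}\tau,\dots,d_{n,r}\tau)$ for all $\tau$. By Lemma \ref{lem:generic}, after omitting finitely many $n$, it contains the image of $\sigma$. On the generic fibre over $Y$ this says that $a_n+Z\subset X$.

3. By the Mordell--Lang theorem \cite{Fa2,McQ}, the closure of $\{a_n\}$ is a finite union of translates $a+W$ of abelian subvarieties, with $a\in\Gamma_0$. The closed sets $a+W+Z$ lie in $X$, and together they contain all $P_n$. So one of them equals $X$. For this one $W=0$, because the stabilizer of $X$ is finite.
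\end{proof}

\begin{proof}[Proof of Theorem A]
We begin with (i). If $X(K)$ is dense, we apply Proposition \ref{prop:core} with $\Gamma_0=A(k)$. Conversely, a modular curve $C_Q$ contains the infinitely many $K$-points $V_dQ$. Hence the $K$-points are dense in any variety of the form \eqref{eq:special}.

To prove (ii), let $Z$ be a component of the closure of $X(K)$. It has dense $K$-points, so it is geometrically integral. The identity component of its stabilizer is an abelian subvariety of $A_K$. By Chow's rigidity theorem it equals $W_K$ with $W\subset A$, as $K/k$ is regular. Now (i) applies to $Z/W$.

In (iii) the condition is sufficient: the points of $\Gamma$ are dense in $mX'$, the map $X'\to mX'$ is finite, and $\Gamma$ is stable under taking preimages. For the converse, put $K'=\bar kK$ and let $L/K'$ be a finite extension over which $X'$ is defined. Take $P\in X'\cap\Gamma$ outside $\Sp(X')$. The map $\sigma\mapsto\sigma P-P$ is a homomorphism from $\Gal(\bar K/K')$ to the torsion subgroup of $A(\bar k)$. It sends $\Gal(\bar K/L)$ to torsion points of $X'-P$ which lie outside $\Sp(X'-P)$. By the uniform Manin--Mumford theorem \cite[Theorem 1.1]{GGK}, the number of such torsion points is bounded in terms of $\dim A$ and the degree of $X'$. Hence there is $m\geq1$, independent of $P$, with $mP\in A(K')$.

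Write $mP=a+R$ with $a\in A(\bar k)$ and $R(\infty)=0$. Then $a$ lies in the divisible hull $\Gamma_0$ of $A(k)$, and a nonzero multiple of $R$ lies in $\Lambda(A)$. The group of $K'$-points vanishing at $\infty$ is torsion free. So $R$ is fixed by $\Gal(K'/K)$, and $R\in\Lambda(A)$. The variety $mX'$ has finite stabilizer, and Proposition \ref{prop:core} applies to it.
\end{proof}

\section{Faltings heights and the proof of Theorem C}\label{sec:northcott}

We first collect the estimates that we need from the literature. We then combine them with Proposition \ref{prop:integral} (ii) and Lemma \ref{lem:lead}.

\subsection{Preliminaries}

Let $M$ be an abelian variety over $\QQ$ of dimension $n\geq1$, with conductor $N_M$. Its Faltings height over $\QQ$ is
$$h(M)=-\frac12\log\Bigl(2^{-n}\Bigl|\int_{M(\CC)}\alpha\wedge\bar\alpha\Bigr|\Bigr),$$
where $\alpha$ generates the invariant $n$-forms on the N\'eron model. The stable height satisfies $h_F(M)\leq h(M)$. Let $e_1,\dots,e_n$ be a basis of the Lie algebra of the N\'eron model. For the Riemann form of any polarization, $M(\CC)$ has volume at least $1$. This volume equals $e^{-2h(M)}\|e_1\wedge\dots\wedge e_n\|^2$, and therefore
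\begin{equation}\label{eq:covolume}
\|e_1\wedge\dots\wedge e_n\|\geq e^{h(M)}.
\end{equation}

In (a)--(c) below, the constants and the exponent $\kappa$ depend only on the dimension and on the degree of the number field, and in (b) also on the degree of the polarization.
\begin{itemize}
\item[(a)] If two abelian varieties $A_1,A_2$ are isogenous over a number field, then there is an isogeny between them of degree $\ll\max(1,h_F(A_1))^\kappa$; see \cite{MW2} or \cite[Th\'eor\`eme 1.4]{GR1}. An isogeny of degree $d$ changes $h_F$ by at most $\frac12\log d$ \cite{Fa1}. By a theorem of Bost, $h_F$ is bounded below in terms of the dimension; see \cite{GR2}.
\item[(b)] For a polarized abelian variety $A$ over a number field, the discriminant of $\End(A_{\bar\QQ})$ with respect to the Rosati trace form is $\ll\max(1,h_F(A))^\kappa$ \cite{MW1}.
\item[(c)] We have $\log N_M\ll\max(1,h(M))$. Indeed, Pazuki \cite[Theorem 1.1]{Pa} proves this for the product of the primes of bad reduction, and the conductor exponents are bounded in terms of $n$ \cite{BK}.
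\item[(d)] For every $\epsilon>0$ and every newform $f$ of weight two, $\nu_f\gg_\epsilon N_f^{-\epsilon}$. This is the lower bound of Hoffstein--Lockhart \cite{HL} for the adjoint $L$-function at $1$. If $A_f$ is a factor of $M$, then $N_f\leq N_M$ by Carayol \cite{Car}.
\end{itemize}

\subsection{Proof}

\begin{proof}[Proof of Theorem C]
All implied constants and exponents depend only on $k$ and $B$. Let $(A,\lambda)$ be as in the theorem, with $A\neq0$. By \eqref{eq:weil}, the given points form a set $\Sigma\subset\Lambda(A')$ of bounded height, where $A'=\Res_{k/\QQ}A$. Their images generate a modular abelian subvariety of $A'$. Let $M$ be the sum of those isotypic components of $A'$ over $\QQ$ which share a simple factor with this subvariety.

Then $M$ is modular and stable under $\End(A')$, we have $\Sigma\subset\Lambda(M)$, and the natural map $M_k\to A$ is surjective. We give $M$ the polarization induced by $\lambda'$, and we use the notation of Sections \ref{sec:dirichlet} and \ref{sec:bounded} for $M$. Put $n=\dim M$ and $h=\max(1,h(M))$.

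1. We construct small endomorphisms. The variety $M_k$ is isogenous to $A\times A''$ for some $A''$. As in \cite[\S8]{vK}, the facts in (a) give $h_F(A)\ll h$, and so $h_F(A')=[k:\QQ]h_F(A)\ll h$. On nonzero endomorphisms of $A'_{\bar\QQ}$ the Rosati form is at least $1/\deg\lambda'$. By (b) and Minkowski's second theorem, $\End(A'_{\bar\QQ})\otimes\QQ$ is spanned by endomorphisms of Rosati norm $\ll h^\kappa$.

The Galois group acts on this lattice by isometries, through a finite group of bounded order. We take the traces of our endomorphisms under this group and restrict them to $M$. This gives a subset $\mathcal B\subset\End(M)$ which spans $\End(M)\otimes\QQ$. Its elements have operator norm $\ll h^\kappa$ on $\ft_\CC$, since the Rosati norm dominates the operator norm.

2. We construct a short tangent vector. Let $\ft=\bigoplus_{i=1}^s\ft_i$ be as in \eqref{eq:isotypic}. By the choice of $M$, for each $i$ there is $P_i\in\Sigma$ such that $c(P_i)$ has a nonzero component in $\cP(\ft_i)$. For a suitable integer $0\leq t\leq s^2$, the point $P=\sum t^iP_i$ has the property that all components $c^{(i)}\in\cP(\ft_i)$ of $c=c(P)$ are nonzero. By \eqref{eq:rankin} and orthogonality,
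$$\sum_iH(c^{(i)})=H(c)\ll1.$$
We apply Lemma \ref{lem:lead} to each $c^{(i)}$, with a common set $S$, and add the results. This gives one order $\varepsilon$ for which the vector $w=\sum_i\lead_\varepsilon(c^{(i)})$ satisfies
\begin{equation}\label{eq:short}
\|w\|^2\ll\nu^{-1}.
\end{equation}

3. We construct a nonzero integer. Every component of $w$ is nonzero. By \eqref{eq:isotypic} there are $\beta_1,\dots,\beta_n\in\mathcal B$ such that the $\beta_lw$ form a basis of $\ft$. Proposition \ref{prop:integral} (ii), applied to the points $\beta_lP$, shows that $\det(\beta_1c,\dots,\beta_nc)$ has integer coefficients.

Let $m_i$ be the largest monomial of $c^{(i)}$ for the order $\varepsilon$. The $\beta_l$ preserve each $\ft_i$. Hence the determinant is a homogeneous polynomial of degree $\dim\ft_i$ in the coordinates of $c^{(i)}$, for each $i$. Since the order is compatible with multiplication, the coefficient of $\prod m_i^{\dim\ft_i}$ equals $\det(\beta_1w,\dots,\beta_nw)$. So this last determinant, taken with respect to $\ft_\ZZ$, is a nonzero integer.

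4. Hadamard's inequality, \eqref{eq:covolume} and \eqref{eq:short} now give
$$e^{h(M)}\leq\prod_l\|\beta_lw\|\ll h^{n\kappa}\nu^{-n/2}.$$
By (c) and (d), with $\epsilon$ small enough, we have $\nu^{-n/2}\ll e^{h/2}$. It follows that $h\ll1$, and then $N_M\ll1$ by (c). The quotient $A$ of $M_k$ therefore has good reduction outside a finite set of places which depends only on $k$ and $B$. By Faltings \cite{Fa1} there are only finitely many such polarized abelian varieties of bounded dimension and degree.
\end{proof}

\section{Proof of Theorem B and applications}\label{sec:uniform}

We first combine the previous results to prove Theorem B. We then give three consequences for individual modular curves.

\subsection{Proof of Theorem B}

\begin{proof}
1. Let $(A,\lambda,X)$ be as in the theorem. The $K$-points are dense in each modular curve, hence in $X_K$. Theorem A gives $X_K=P+Z_K$, where $Z=C_{Q_1}+\dots+C_{Q_r}$ with nonzero $Q_i\in\Lambda(A)$. Evaluating at $\infty$ gives $P(\infty)+Z\subset X$, and equality follows from the dimensions. After a translation we may assume that $X=Z$.

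Each summand raises the dimension of the partial sum, since otherwise it would stabilize that sum and hence $X$. Thus $r=\dim X\leq B$.

2. We show that there are finitely many pairs $(A,\lambda)$. Fix $i$. As $\Sp(X_\CC)\neq X_\CC$, there is a complex point $x$ on the sum of the other curves such that $x+C_{Q_i}$ is not contained in $\Sp(X_\CC)$. Then the point $x+Q_i\in X(F)$ satisfies $x+Q_i+W_F\not\subset X_F$ for every nonzero abelian subvariety $W\subset A_\CC$. Proposition \ref{prop:height} bounds $\hh_\lambda(Q_i)=\hh_\lambda(x+Q_i)$ in terms of $B$. The curves $C_{Q_i}$ generate $A$, so Theorem C applies.

3. Fix $(A,\lambda)$, and suppose that infinitely many distinct varieties $X_n=\sum_{i=1}^rC_{Q_{n,i}}$ occur. By step 2 and Proposition \ref{prop:structure}, we may assume that $Q_{n,i}=\sum_lV_{d_{n,i,l}}R_{i,l}$ for each $i$, with fixed points $R_{i,l}$ and a separated sequence. Put $Z_i=\sum_lC_{R_{i,l}}$, so that $C_{Q_{n,i}}\subset Z_i$.

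By Lemma \ref{lem:generic}, for large $n$, every complex translate of $X_n$ which contains $C_{Q_{n,i}}$ contains $Z_i$. In the inclusion $\sum_iC_{Q_{n,i}}\subset X_n$ we can therefore replace the summands by the $Z_i$, one at a time. It follows that $X_n=\sum_iZ_i$ for all large $n$, a contradiction.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:ample}
Let $X\subset A$ be a geometrically integral subvariety over $k$ such that $X_\CC$ contains no sum of two curves. Then there are finitely many points $P_1,\dots,P_t$ such that $X(K)=\{V_dP_i:d\geq1,\ 1\leq i\leq t\}$. In particular $X$ contains only finitely many modular curves. This applies if $X$ is smooth with ample cotangent bundle.
\end{corollary}
\begin{proof}
The set $\Sp(X_\CC)$ is empty. So $X(k)$ is finite by \cite{Fa2}, and $X(K)$ has bounded height by Proposition \ref{prop:height}. Call a non-constant point primitive if it is not of the form $V_dP$ with $d>1$. The order of vanishing at $\infty$ shows that each non-constant point of $X(K)$ is $V_dP$ for some primitive $P\in X(K)$.

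Suppose that there are infinitely many distinct primitive points $P_n\in X(K)$. Along a subsequence we have $P_n=a+\sum V_{d_{n,i}}Q_i$ as in Proposition \ref{prop:structure}. Lemma \ref{lem:generic} gives $a+\sum_{i=0}^rC_{Q_i}\subset X$, so exactly one $Q_i$ is nonzero. By primitivity $P_n=a+Q_i$ for all $n$, a contradiction.

Finally, if $X$ is smooth and contains $C+C'$, then a tangent vector of $C$ gives a nonzero section of the tangent bundle of $X$ along a translate of $C'$. This is impossible if the cotangent bundle is ample.
\end{proof}

\begin{corollary}\label{cor:simple}
Let $B\geq1$. There are only finitely many geometrically simple polarized abelian varieties $(A,\lambda)$ over $k$, with $\dim A\leq B$ and $\deg\lambda\leq B$, in which some modular curve lies on a proper irreducible subvariety of $A_\CC$ of degree at most $B$.
\end{corollary}
\begin{proof}
Such a subvariety contains no translate of a nonzero abelian subvariety. So Proposition \ref{prop:height} bounds the height of the modular parametrization in terms of $B$. The curve generates the simple variety $A$, and Theorem C applies.
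\end{proof}

The last application allows arbitrary covers of small degree of the curves $X_1(N)$. These covers may be ramified anywhere.

\begin{corollary}
Let $g\geq2$. There are only finitely many curves $X$ over $k$ of genus $g$, with geometrically simple Jacobian, which are dominated over $k$ by a cover of some $X_1(N)_k$ of degree smaller than the gonality of $X_\CC$.
\end{corollary}
\begin{proof}
Let $d$ be the degree of the cover. Then $d<g$, and we obtain a non-constant morphism $X_1(N)_k\to\mathrm{Sym}^dX$. Its composition with the map to $\mathrm{Pic}^dX$ is not constant, since $X_\CC$ has no pencil of degree $d$. Subtracting the value at $\infty$ gives a modular curve in the Jacobian, which lies on a complex translate of the theta divisor. Corollary \ref{cor:simple} and Torelli's theorem complete the proof.
\end{proof}

\end{document}
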